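\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\Real}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Res}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\jx}{\langle x\rangle}

\title[Inverse scattering at two energies]{Recovering rapidly decaying potentials from scattering at two energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on $\Real^n$, $n\geq3$, a generic real Schwartz potential is determined, among all real Schwartz potentials, by its scattering matrix at any two positive energies. Every exponentially decaying potential is determined in the same way among potentials of sufficiently fast polynomial decay and sufficient smoothness. In particular, no non-zero real Schwartz potential is transparent at two energies. These results follow from a nonlinear Paley--Wiener theorem: the potential decays exponentially if and only if its partial wave amplitudes at two energies do.
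\end{abstract}

\maketitle

\section{Introduction}

In this paper, we recover an entire potential, and not only its behaviour at infinity, from the scattering matrix at two energies, without assuming that the unknown potential decays exponentially. Joshi and S\'a Barreto \cite{JS} proved that one energy determines a short range classical symbol modulo Schwartz functions. Christiansen and Joshi \cite{CJ} extended this to perturbations of $\Delta^k$, using finitely many energies, and noted that the recovery of the whole perturbation at fixed energy was open even for $k=1$. The difficulty is visible in the Born approximation. Data at energies up to $\lambda^2$ then give the Fourier transform of the potential on the ball of radius $2\lambda$, and this does not determine a Schwartz function. The uniqueness proved here is therefore a nonlinear effect.

Throughout, $n\geq 3$, $\Delta=-\sum\partial_j^2$ on $\Real^n$, and potentials are real. We write $S_V(\lambda)$ for the scattering matrix of $\Delta+V$ at energy $\lambda^2$. It is a unitary operator on $L^2(\Sp^{n-1})$, normalized so that $S_0(\lambda)=\Id$. The absolute scattering matrix of \cite{CJ} carries the same information.

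We say that a potential is \emph{exponentially decaying} if it is measurable and bounded by $Ce^{-c|x|}$ for some $C,c>0$. Let $\cV_N$ be the class of potentials $V=V'+V''$, where $V''$ is exponentially decaying and
\begin{equation}\label{eq:class}
|V'(x)|\leq C(1+|x|)^{-N},\qquad \|\partial^\gamma V'\|_{L^\infty}\leq C\quad\text{for }|\gamma|\leq N .
\end{equation}
This class contains every real Schwartz function. In the statements below, $N$ is a large integer depending only on $n$, fixed in Section \ref{s:decay}.

We prove

\begin{thm}\label{thm:generic}
There is a dense $G_\delta$ subset $\mathcal G$ of the real Schwartz space with the following property. If $V\in\mathcal G$, $W\in\cV_N$, and $S_V(\lambda)=S_W(\lambda)$ for two distinct values of $\lambda>0$, then $V=W$.
\end{thm}

The two energies are arbitrary, neither potential need be small, and $W$ need not be generic. Note that the exponentially decaying potentials form a meagre subset of the Schwartz space. For them we prove

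\begin{thm}\label{thm:exp}
Let $V$ be exponentially decaying and let $W\in\cV_N$. If $S_V(\lambda)=S_W(\lambda)$ for two distinct values of $\lambda>0$, then $V=W$.
\end{thm}

Together with the recovery of asymptotics, this gives

\begin{cor}\label{cor:symbol}
In Theorems \ref{thm:generic} and \ref{thm:exp}, $W$ may also be any real classical symbol of order $-2$. In particular, if $W$ is such a symbol or $W\in\cV_N$, and $S_W(\lambda)=\Id$ for two values of $\lambda>0$, then $W=0$.
\end{cor}

One energy is not enough for the last statement. Grinevich and Novikov \cite{GN} constructed non-zero radial Schwartz potentials on $\Real^2$ with $S_W(\lambda)=\Id$ at a given energy. The same radial profiles are transparent in every even dimension, since the radial equations there, of orders $l+(n-2)/2$, are among the two-dimensional ones. Reality is also essential. If $W$ is complex and $\hat W$ is supported in $\{p_1>2\lambda\}$, then every term of the Born series vanishes at all energies up to $\lambda^2$; compare \cite{LM}.

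Our main result on the direct problem is that two energies determine the rate of decay of the potential. Let $\Pi_l$ be the projection onto the spherical harmonics of degree $l$, and put
\[
\alpha_\lambda(l)=\|(S_V(\lambda)-\Id)\Pi_l\| .
\]

\begin{thm}\label{thm:pw}
Let $V\in\cV_N$, $0<\lambda_1<\lambda_2$ and $0<\sigma\leq1$. Then $V=O(e^{-c|x|^\sigma})$ for some $c>0$ if and only if
\[
\alpha_{\lambda_1}(l)+\alpha_{\lambda_2}(l)=O(e^{-c'l^\sigma})
\]
for some $c'>0$. Likewise, $V=O(|x|^{-\infty})$ if and only if this sum is $O(l^{-\infty})$.
\end{thm}

For $\sigma=1$ the condition says that the two scattering amplitudes are real analytic. The passage from the potential to the amplitude is classical, and the converse is what is new. The same proof applies to the Helmholtz equation $\Delta u=\lambda^2(1-V)u$.

\begin{thm}\label{thm:acoustic}
Theorems \ref{thm:generic}, \ref{thm:exp} and \ref{thm:pw} remain true with $S_V(\lambda)$ and $S_W(\lambda)$ replaced by $S_{\lambda^2V}(\lambda)$ and $S_{\lambda^2W}(\lambda)$.
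\end{thm}

Our approach is to test the two scattering matrices on Bessel beams $F(x_1,x_2)e^{itx_n}$, with the same $F$ at both energies. The first Born terms then cancel exactly. The second Born terms differ by a quadratic form in $VF$ which is positive outside a bounded set of frequencies. We choose $F$ exponentially small in a large cylinder, so that only the tail of $V$ is illuminated. Two errors remain: the low frequencies of $VF$, and the wave which the tail sends into the region where $V$ is large. Both are controlled using the fact that, for $n\geq3$, each momentum transfer arises from a connected family of pairs of directions. The result is that any bound on the tail of $V$ improves itself, until it reaches the rate of decay of the data.

Varying the energy at fixed transverse momentum goes back to Faddeev \cite{Fa}. The positivity we use is the second order form of that in the forward dispersion relation of Khuri \cite{Kh}, and the idea of extracting analyticity from such positivity is due to Martin \cite{Ma}.

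Uniqueness at one energy, when \emph{both} potentials decay exponentially, was proved by Novikov \cite{No}; see also Eskin and Ralston \cite{ER} and Uhlmann and Vasy \cite{UV}. We use this theorem in Section \ref{s:ip}. Weder and Yafaev \cite{WY} treat potentials which are finite sums of homogeneous terms near infinity. Transparent potentials on $\Real^3$, decaying like $|x|^{-3/2}$, were found by Newton \cite{Ne} and Sabatier \cite{Sa}.

The results closest to ours use a whole interval of energies. Grinevich and Novikov \cite[Theorem 4]{GN} showed that a potential transparent on an interval vanishes. Novikov and Henkin \cite{NH} showed that an interval determines the Fourier transform of the potential on a ball. Whether an interval determines a Schwartz potential is asked by Feldman, Salo and Uhlmann \cite[Question 1.4.7]{FSU}. Qiu, Xu and Zhao \cite{QXZ} record this as open, and answer it when the difference of the potentials satisfies a quasi-analyticity condition. Theorem \ref{thm:generic} answers it for generic $V$ and arbitrary $W$, with two energies in place of an interval.

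We do not prove that every Schwartz potential lies in $\mathcal G$, and the question of \cite{FSU} remains open for pairs of potentials outside $\mathcal G$. Our argument does not cover $n=2$ or higher powers of $\Delta$, and we have not tried to make $N$ small.

\section{Basic scattering theory of $\Delta+V$}\label{s:bst}

In this section, we recall the facts we need about the resolvent, and show that the scattering amplitude depends continuously on the potential in a weak topology.

We write $\jx=1+|x|$, $L^2_s=\jx^{-s}L^2(\Real^n)$ and $\hat f(p)=\int e^{-ip\cdot x}f(x)\,dx$, and we let $(\cdot,\cdot)$ be the $L^2$ pairing. Measures on spheres and rotation groups have total mass one. We assume that $|V|\leq C\jx^{-2n}$.

By the limiting absorption principle and the absence of positive eigenvalues \cite{Ag}, for every $\lambda>0$ the operators
\[
\Res_0^\pm(\lambda)=(\Delta-\lambda^2\mp i0)^{-1},\qquad
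\Res(\lambda)=(\Delta+V-\lambda^2-i0)^{-1}
\]
are bounded from $L^2_n$ to $L^2_{-n}$. The operators $\Res_0^\pm(\lambda)$ are compact and norm continuous in $\lambda$, and $\Id+\Res_0^+V$ is invertible on $L^2_{-n}$. Put $T=V-V\Res V$. The resolvent identity gives $\Res=\Res_0^+-\Res_0^+T\Res_0^+$, so for $v\in L^2_{-n}$
\begin{equation}\label{eq:born}
(Tv,v)=(Vv,v)-(\Res_0^+Vv,Vv)+(T\Res_0^+Vv,\Res_0^-Vv).
\end{equation}
Since $\jx^n|V|\leq C|V|^{1/2}$, we also have
\begin{equation}\label{eq:Tbound}
|(Tu,u')|\leq C\,\||V|^{1/2}u\|_{L^2}\,\||V|^{1/2}u'\|_{L^2}.
\end{equation}

With $e_\omega(x)=e^{i\lambda\omega\cdot x}$, the scattering amplitude is
\begin{equation}\label{eq:amp}
A(\theta,\omega)=(Te_\omega,e_\theta)=\hat V(\lambda\theta-\lambda\omega)-Q(\theta,\omega),
\qquad Q(\theta,\omega)=(\Res Ve_\omega,Ve_\theta).
\end{equation}
The operator $S_V(\lambda)-\Id$ has kernel $-ic_n\lambda^{n-2}A(\theta,\omega)$, where $c_n>0$.

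The convolution kernel $G^\pm_\mu(x)$ of $\Res_0^\pm(\mu)$ is given by a Hankel function. It is holomorphic in $\re\mu>0$ and locally integrable in $x$. Locally uniformly in $\mu$,
\begin{equation}\label{eq:green}
|G^\pm_\mu(x)|\leq C\big|e^{\pm i\mu|x|}\big|\qquad\text{for }|x|\geq1 .
\end{equation}
For real $\mu>0$ it follows that
\begin{equation}\label{eq:supbound}
\|\Res_0^\pm(\mu)f\|_{L^\infty}\leq C(\|f\|_{L^1}+\|f\|_{L^\infty}),
\end{equation}
and we have Stone's formula
\begin{equation}\label{eq:stone}
G^+_\mu(x)-G^-_\mu(x)=c_n'\mu^{n-2}\int_{\Sp^{n-1}}e^{i\mu\theta\cdot x}\,d\theta .
\end{equation}

\begin{lemma}\label{l:cont}
Suppose that $|V_i|\leq C\jx^{-2n}$ uniformly in $i$, that $V_i\to V$ weak-$*$ in $L^\infty$, and that $\lambda_i\to\lambda>0$. Then the amplitude of $V_i$ at $\lambda_i$ converges pointwise to that of $V$ at $\lambda$.
\end{lemma}

\begin{proof}
The amplitude of $V_i$ is $(V_iu_i,e^{i\lambda_i\theta\cdot x})$, where
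\[
u_i+\Res_0^+(\lambda_i)V_iu_i=e^{i\lambda_i\omega\cdot x}.
\]
Suppose that $u_i$ is bounded in $L^2_{-n}$. By compactness of $\Res_0^+$, every subsequence has a further subsequence converging in $L^2_{-n}$, say to $u$. Along it $V_iu_i\to Vu$ weakly in $L^2_n$. Thus $u$ is the unique solution of the limiting equation, and the amplitudes converge. If $u_i$ were unbounded, the same argument applied to $u_i/\|u_i\|$ would give a non-zero null vector of $\Id+\Res_0^+(\lambda)V$.
\end{proof}

\section{Spherical harmonics and the Born term}\label{s:sh}

In this section, we study the spherical harmonic expansion of a kernel of the form $\Phi(\theta-\omega)$. We show that the part in which \emph{both} degrees are large controls the approximation of $\Phi$ by polynomials.

We denote by $\cH_l$ the space of spherical harmonics of degree $l$ on $\Sp^d$. Recall that $\dim\cH_l\leq C(1+l)^{d-1}$, and that $\|Y\|_\infty\leq(\dim\cH_l)^{1/2}\|Y\|_2$ for $Y\in\cH_l$. A \emph{circle of radius} $\varrho$ is a curve
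\[
Z(\phi)=Z_0+\varrho(U\cos\phi+U'\sin\phi)
\]
with $U,U'$ orthonormal. We begin with two elementary lemmas.

\begin{lemma}\label{l:circle}
Let $Z(\phi)$ be a circle of radius $\varrho$.
\begin{enumerate}
\item[(i)] Let $x'$ be the projection of a real vector $x$ on the span of $U,U'$. If $m\geq1.01\varrho|x'|$, the Fourier coefficients of order $\pm m$ of $e^{ix\cdot Z(\phi)}$ have modulus at most $e^{-m/2000}$.
\item[(ii)] Suppose that the circle lies on $\Sp^d$ and that $P$ is a polynomial of degree at most $l$. If $m\geq1.01\varrho l$, the Fourier coefficients of order $\pm m$ of $P(Z(\phi))$ have modulus at most $e^{-m/2000}\sup_{\Sp^d}|P|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z=Z(\phi+i\tau)$. In case (i), $|e^{ix\cdot Z}|\leq e^{\varrho|x'|\sinh|\tau|}$. In case (ii), $Z\cdot Z=1$ by analytic continuation. Hence $Z=U_1\cos(iu)+U_2\sin(iu)$, with $U_1,U_2$ orthonormal and $\sinh u=|\im Z|=\varrho\sinh|\tau|$. On the great circle through $U_1,U_2$, the function $P$ is a trigonometric polynomial of degree at most $l$, so Bernstein's bound gives
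\[
|P(Z)|\leq e^{lu}\sup|P|\leq e^{\varrho l\sinh|\tau|}\sup|P| .
\]
In both cases we shift the contour to $\tau=\pm0.1$, and use $0.1-(\sinh0.1)/1.01>1/2000$.
\end{proof}

\begin{lemma}\label{l:great}
Let $G$ be continuous on $\Sp^d$, $d\geq2$. If the Fourier coefficient of order $l$ of $G$ on every great circle has modulus at most $\gamma$, then $\|\Pi_lG\|_\infty\leq\gamma\dim\cH_l$.
\end{lemma}

\begin{proof}
Let $Z(\phi)=(\cos\phi,\sin\phi,0,\dots,0)$, and for $\rho\in SO(d+1)$ put
\[
\mathcal TG(\rho)=\frac1{2\pi}\int_0^{2\pi}G(\rho Z(\phi))e^{-il\phi}\,d\phi .
\]
The map $\mathcal T$ is bounded from $L^2(\Sp^d)$ to $L^2(SO(d+1))$. It sends each $\cH_k$ to matrix coefficients of that representation, and these representations are irreducible and mutually inequivalent. The functional $Y\mapsto\mathcal TY(\Id)$ on $\cH_l$ has norm at least one, as we see by taking $Y=(Z_1+iZ_2)^l$. Schur's orthogonality relations therefore give
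\[
\gamma^2\geq\|\mathcal TG\|_2^2\geq\|\mathcal T\Pi_lG\|_2^2\geq\|\Pi_lG\|_2^2/\dim\cH_l ,
\]
and the lemma follows.
\end{proof}

For a function $g$ on $\Sp^{n-1}\times\Sp^{n-1}$, let $g_{ab}$ be its component in $\cH_a\otimes\cH_b$. By Lemmas \ref{l:circle}(i) and \ref{l:great}, the component of degree $l$ of $\omega\mapsto e_\omega(x)$ is $O((1+l)^n)$ for all $x$, and is $O((1+l)^ne^{-l/2000})$ for $\lambda|x|\leq0.99\,l$. Put
\begin{equation}\label{eq:beta}
\beta_l=(1+l)^n\Big(e^{-l/2000}+\|\jx^nV\|_{L^2(\lambda|x|\geq0.99l)}\Big).
\end{equation}
Then \eqref{eq:amp} and the formula $T=(\Id-V\Res)V$ give
\begin{equation}\label{eq:Qab}
\|Q_{ab}\|_\infty\leq C\beta_a\beta_b,\qquad \alpha_\lambda(l)\leq C\beta_l .
\end{equation}
Since $S_V(\lambda)-\Id$ is normal, $\|\Pi_l(S_V(\lambda)-\Id)\|=\alpha_\lambda(l)$. Therefore
\begin{equation}\label{eq:Aab}
\|A_{ab}\|_\infty\leq C(1+l)^n\alpha_\lambda(l),\qquad l=\max(a,b).
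\end{equation}

In the next two propositions, $\Phi\in C^1(\Real^n)$ and $g(\theta,\omega)=\Phi(\theta-\omega)$. The constants depend only on $n$. Both proofs use $n\geq3$.

\begin{prop}\label{p:approx}
For every integer $l_0\geq0$ there is a polynomial $P$ on $\Real^n$, of degree at most $l_0$, such that
\[
\sup_{|p|\leq2}|\Phi(p)-P(p)|\leq C\sum_{a+b>l_0}(a+b)^n\|g_{ab}\|_\infty .
\]
\end{prop}

\begin{proof}
We may assume that the sum is finite. Write points of $\Sp^n$ as $Z=(Z',Z_{n+1})$, and put $G(Z)=\Phi(2Z')$. If $Z(\phi)$ is a great circle of $\Sp^n$, the vectors $Z'(\phi)$ span a subspace of $\Real^n$ of dimension at most two. Choose a unit vector $\nu$ orthogonal to it, and put
\[
\theta(\phi)=Z'(\phi)+Z_{n+1}(\phi)\nu,\qquad\omega(\phi)=-Z'(\phi)+Z_{n+1}(\phi)\nu .
\]
These are unit vectors, linear in $(\cos\phi,\sin\phi)$, and $G(Z(\phi))=g(\theta(\phi),\omega(\phi))$. The function $g_{ab}(\theta(\phi),\omega(\phi))$ is a trigonometric polynomial of degree at most $a+b$. So for $l\geq1$, Lemma \ref{l:great} gives
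\[
\|\Pi_lG\|_\infty\leq Cl^{n-1}\sum_{a+b\geq l}\|g_{ab}\|_\infty .
\]
We sum this over $l>l_0$. The remaining part $\sum_{l\leq l_0}\Pi_lG$ is even in $Z_{n+1}$. On substituting $Z_{n+1}^2=1-|Z'|^2$, it becomes a polynomial of degree at most $l_0$ in $p=2Z'$.
\end{proof}

\begin{prop}\label{p:swap}
If $s=a+b\geq100$, then
\[
\|g_{ab}\|_\infty\leq Cs^{n+3}\max\big\{\|g_{a'b'}\|_\infty:\ \tfrac{s}{10}\leq a',b'\leq2s,\ \ a'+b'\geq\tfrac{4s}5\big\}.
\]
\end{prop}

\begin{proof}
Call the maximum $\mathfrak m$. It suffices to show that $\|g_{ab}\|_2\leq Cs^3\mathfrak m$. This is trivial if $a,b\geq s/10$. As $g$ is invariant under
\[
\iota(\theta,\omega)=(-\omega,-\theta),
\]
we may assume that $a<s/10$.

Let $\Phi^J$ be the part of $\Phi(p)$ of degree $J$ in $p/|p|$, and put $g^J=\Phi^J(\theta-\omega)$. Then $g^J$ is the isotypic component of $g$ of type $\cH_J$ for the diagonal action of $SO(n)$. In particular it is $C^1$, and $\|g_{a'b'}\|_2^2=\sum_J\|g^J_{a'b'}\|_2^2$ for all $a',b'$. Moreover,
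\begin{equation}\label{eq:triangle}
g^J_{a'b'}=0\quad\text{unless}\quad|a'-b'|\leq J\leq a'+b' .
\end{equation}
Indeed, if $\cH_J$ occurs in $\cH_{a'}\otimes\cH_{b'}$, comparing weights for the rotations of one plane gives $J\leq a'+b'$. The other inequalities follow because the three representations are self-dual. So it is enough to prove $\|g^J_{ab}\|_2\leq Cs^{5/2}\mathfrak m$ for $4s/5\leq J\leq s$.

Let $k=\lceil s/10\rceil$, let the projections $\Pi_l$ act in $\theta$, and put $u=\sum_{l\leq k}\Pi_lg^J$. By \eqref{eq:triangle}, the degrees of $u$ in $\omega$ lie between $J-k$ and $J+k$. With $p=\theta-\omega$, consider the vector fields
\begin{gather*}
L_{ij}=\theta_i\partial_{\theta_j}-\theta_j\partial_{\theta_i}+\omega_i\partial_{\omega_j}-\omega_j\partial_{\omega_i},\\
X_{hij}=p_hL_{ij}+p_iL_{jh}+p_jL_{hi}.
\end{gather*}
Each $X=X_{hij}$ annihilates $p$, so $Xg^J=0$. The field $L_{ij}$ preserves $\cH_{a'}\otimes\cH_{b'}$ and has norm at most $a'+b'$ there. Multiplication by $p_h$ changes the degree in $\theta$ by at most one. Comparing degrees in the identity $Xu=-X(g^J-u)$, we find
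\[
Xu=\Pi_{k+1}X\Pi_kg^J-\Pi_kX\Pi_{k+1}g^J .
\]
By \eqref{eq:triangle}, the right side involves $O(s)$ components $g^J_{a'b'}$, all with indices in the set defining $\mathfrak m$. Hence $\|Xu\|_2\leq Cs^{3/2}\mathfrak m$.

For $0<|p|<2$, the fibre $\{\theta-\omega=p\}$ is parametrized by $\nu=(\theta+\omega)/|\theta+\omega|$, which ranges over the unit sphere of $p^\perp$. By rotation invariance, $d\theta\,d\omega$ disintegrates into uniform measures on the fibres. The map $\iota$ acts on each fibre by $\nu\mapsto-\nu$. Rotating $p$ to the first axis, we see that
\[
\sum_{h<i<j}|X_{hij}u|^2=|p|^2|\nabla_\nu u|^2 .
\]
Since $\Sp^{n-2}$ is connected, the Poincar\'e inequality on the fibres yields
\[
\big\||p|(u-u\circ\iota)\big\|_2\leq C\sum\|X_{hij}u\|_2\leq Cs^{3/2}\mathfrak m .
\]
The degrees of $p_iu$ in $\theta$ are at most $k+1$, while those of $p_i(u\circ\iota)$ are at least $J-k-1>k+1$. These two functions are thus orthogonal, and so $\||p|u\|_2\leq Cs^{3/2}\mathfrak m$.

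Finally, for fixed $\omega$ we have $\|u(\cdot,\omega)\|_\infty^2\leq Ck^{n-1}\|u(\cdot,\omega)\|_2^2$. If $c$ is small, the cap $|\theta-\omega|\leq c/k$ therefore carries at most half of $\|u(\cdot,\omega)\|_2^2$. We conclude that
\[
\|g^J_{ab}\|_2\leq\|u\|_2\leq Ck\,\||p|u\|_2\leq Cs^{5/2}\mathfrak m.\qedhere
\]
\end{proof}

\section{The decay of the potential}\label{s:decay}

In this section, we show that a bound on $V$ can be improved by one power of $|x|$, as long as the data at two energies decay faster. We use the weights
\begin{equation}\label{eq:psi}
\psi(r)=\psi_{M,L}(r)=N\log(1+r)+M\log\Big(1+\frac r{LM}\Big),
\end{equation}
where $L\geq1$ and $M\geq0$. The second term is taken to be zero for $M=0$, and it increases to $r/L$ as $M\to\infty$. We prove

\begin{prop}\label{p:main}
There is $N=N(n)$ with the following property. Let $V\in\cV_N$, $0<\lambda_1<\lambda_2=1$ and $K\geq1$. Then there are $R_0$ and $L_0$ such that, for all $M\geq0$ and $L\geq L_0$, the bounds
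\begin{align}
|V(x)|&\leq Ke^{-\psi(|x|)},&& x\in\Real^n,\label{eq:H1}\\
\alpha_{\lambda_j}(l)&\leq Ke^{-3\psi(l)/\lambda_1},&& l\geq0,\ j=1,2,\label{eq:H2}
\end{align}
imply that $|V(x)|\leq\jx^{-1}e^{-\psi(|x|)}$ for $|x|\geq R_0$.
\end{prop}

It is essential that $R_0$ does not depend on $M$ or $L$. The proof occupies the rest of the section. We assume \eqref{eq:H1} and \eqref{eq:H2}, fix a point $x^0$, and put
\[
R=|x^0|/1.01,\qquad\eps=e^{-\psi(R)},\qquad B=(R/\psi(R))^{1/5}.
\]
Constants $C,c>0$ may depend on $V$, $K$, $N$ and $\lambda_1$, but not on $x^0$, $M$ or $L$. We always take $R$ and $L$ larger than such a constant. Exponents denoted $C_n$ depend on $n$ alone, and in particular not on $N$. We write
\[
X\prec Y\quad\text{if}\quad X\leq CR^{C_n}Y .
\]

We shall use the following remarks repeatedly. As $\psi(R)/R\leq N\log(1+R)/R+1/L$, the number $B$ is as large as we please. Also $B\leq R^{1/5}$, $\eps\leq R^{-N}$ and $\log(1/\eps)\leq R$. A quantity which is $O(e^{-cR/B^4})=O(\eps^{cB})$ is $O(\eps^3)$, and we call it \emph{negligible}. Since $\psi(r)-N\log(1+r)$ is non-decreasing,
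\[
\int_r^\infty s^ke^{-\psi(s)}\,ds\leq Cr^{k+1}e^{-\psi(r)}\qquad\text{for }r\geq1,\ 0\leq k\leq N-2 .
\]
The same holds for sums, and with $\psi$ replaced by a larger multiple of itself. We only need this for finitely many $k$ depending on $n$, and we take $N$ large enough to allow them.

\begin{lemma}\label{l:psi}
The weight has the following properties.
\begin{enumerate}
\item[(i)] $\psi(tr)\geq t\psi(r)$ for $0\leq t\leq1$.
\item[(ii)] If $r_1,r_2\geq r/10$ and $r_1+r_2\geq1.1r$, then $\psi(r_1)+\psi(r_2)\geq1.1\psi(r)$.
\item[(iii)] $\psi(BR)\geq1.05\,\psi(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $\psi$ is concave and $\psi(0)=0$. For (ii), if both $r_i\leq r$ we apply (i) to each. Otherwise one term is at least $\psi(r)$ and the other is at least $\psi(r)/10$.

For (iii), it suffices to show that the larger of the two terms of $\psi(R)$ grows by a factor $1.1$. If this is the first term, then $B^5\geq R/(2N\log(1+R))$, and so $BR\geq(1+R)^{1.1}$. If it is the second, put $t=R/(LM)$. As $\log(1+t)\leq t/\sqrt{1+t}$,
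\[
B^5\geq\frac{Lt}{2\log(1+t)}\geq\frac L2(1+t)^{1/2}.
\]
For $L\geq64$ this gives $1+Bt\geq1+2t(1+t)^{0.1}\geq(1+t)^{1.1}$.
\end{proof}

We now introduce the beams. Choose coordinates so that $x^0$ lies on the positive $x_1$ axis. Put $m=\lceil B^{-2}|x^0|\rceil$ and $\kappa=m/|x^0|$, so that
\[
m=1.01\kappa R,\qquad B^{-2}\leq\kappa\leq2B^{-2},
\]
and $e^{-m/2000}$ is negligible. With $\xi(\phi,t)=(\kappa\cos\phi,\kappa\sin\phi,0,\dots,0,t)$, let
\begin{equation}\label{eq:beam}
v_t(x)=\frac1{2\pi}\int_0^{2\pi}e^{i\xi(\phi,t)\cdot x}e^{im\phi}\,d\phi=F(x)e^{itx_n},
\qquad f=VF .
\end{equation}
The function $F$ and all its partial derivatives are bounded by one. We have $|F(x)|=|J_m(\kappa|x_\perp|)|$, where $x_\perp=(x_1,x_2)$. By Cauchy's asymptotic formula for $J_m(m)$, \cite[\S8.2]{Wa},
\begin{equation}\label{eq:lower}
|F(x^0)|=J_m(m)\geq cR^{-1/3}.
\end{equation}
By Lemma \ref{l:circle}(i), $F$ is negligible for $|x_\perp|\leq R$. Hence
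\begin{equation}\label{eq:fsize}
\|f\|_{L^1}+\|f\|_{L^\infty}\prec\eps,\qquad\|\hat f\|_{C^1}\leq C .
\end{equation}
We put $t_j=(\lambda_j^2-\kappa^2)^{1/2}$, so that $v_{\pm t_j}$ are free waves of energy $\lambda_j^2$. We write $\mathbf e=(0,\dots,0,1)$.

Our first step is to show that the low frequencies of $f$ are much smaller than \eqref{eq:fsize} suggests. This uses only the higher energy.

\begin{lemma}\label{l:low}
If $t\in\Real$, $\zeta\in\Real^n$ and $|\zeta|^2+\kappa^2+t^2\leq2$, then $|\hat f(\zeta-t\mathbf e)|\prec\eps^{1.1}$.
\end{lemma}

\begin{proof}
At $\lambda=1$, let $g(\theta,\omega)=\hat V(\theta-\omega)=A+Q$. For $l\geq R/10$ we have $\psi(l)/l\leq10B^{-5}\leq1/2000$. So \eqref{eq:beta} and \eqref{eq:H1} give $\beta_l\leq Cl^{C_n}e^{-\psi(0.99l)}$. By \eqref{eq:Qab}, \eqref{eq:Aab} and \eqref{eq:H2},
\[
\|g_{a'b'}\|_\infty\leq C(a'+b')^{C_n}e^{-\psi(0.99a')-\psi(0.99b')}\qquad\text{for }a',b'\geq R/10 .
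\]
Let $s=a+b>1.4R$ and $r=s/1.4$. For the indices in Proposition \ref{p:swap}, the numbers $0.99a'$ and $0.99b'$ are at least $r/10$, and their sum is at least $0.99\cdot1.12\,r>1.1r$. That proposition and Lemma \ref{l:psi}(ii) give
\[
\|g_{ab}\|_\infty\leq Cs^{C_n}e^{-1.1\psi(s/1.4)} .
\]
By Proposition \ref{p:approx}, there is a polynomial $P$ of degree at most $1.4R$ with
\begin{equation}\label{eq:VP}
\sup_{|p|\leq2}|\hat V(p)-P(p)|\prec\eps^{1.1}.
\end{equation}

Now
\[
\hat f(\zeta-t\mathbf e)=\frac1{2\pi}\int_0^{2\pi}\hat V(\zeta-\xi(\phi,t))e^{im\phi}\,d\phi .
\]
With $z^2=4-2(|\zeta|^2+\kappa^2+t^2)\geq0$, the curve
\[
Z(\phi)=\tfrac12\big(\zeta-\xi(\phi,t),\ \zeta+\xi(\phi,t),\ z\big)
\]
is a circle of radius $\kappa/\sqrt2$ on $\Sp^{2n}$. In particular $|\zeta-\xi|\leq2$, so by \eqref{eq:VP} we may replace $\hat V$ by $P$ in the integral. The polynomial $P(2Z_1,\dots,2Z_n)$ has modulus $\prec1$ on $\Sp^{2n}$. Since $1.4<\sqrt2$, we have $m\geq1.01(\kappa/\sqrt2)\deg P$. By Lemma \ref{l:circle}(ii), the integral of $P$ is $\prec\eps^3$.
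\end{proof}

Next we estimate the wave which the tail of $V$ sends towards the origin. Lemma \ref{l:low} controls the difference of the outgoing and incoming waves, and we separate the two by analytic continuation in $t$.

\begin{lemma}\label{l:core}
Let $j\in\{1,2\}$ and $t_0\in\{t_j,-t_j\}$. For both signs and all $|y|\leq R/2$,
\[
|\Res_0^\pm(\lambda_j)(Vv_{t_0})(y)|\prec\eps^{1.05}.
\]
\end{lemma}

\begin{proof}
We take $t_0=t_j$; for $-t_j$, the upper and lower half-planes below are exchanged. Let $f_0$ equal $f$ on $\{|x_\perp|\geq R,\ |x|\leq BR\}$ and vanish elsewhere. By Lemma \ref{l:psi}(iii),
\begin{equation}\label{eq:cut}
\|f-f_0\|_{L^1}+\|f-f_0\|_{L^\infty}\prec\eps^{1.05}.
\end{equation}
Put $\delta=B^{-3}$. On the complex disc $|t-t_0|\leq\delta$, define the holomorphic functions
\begin{gather*}
\mu(t)=(2\lambda_j^2-\kappa^2-t^2)^{1/2},\qquad\mu(t_0)=\lambda_j,\\
w_\pm(t)=\int G^\pm_{\mu(t)}(y-x)\,e^{it(x_n-y_n)}f_0(x)\,dx .
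\end{gather*}
By \eqref{eq:supbound} and \eqref{eq:cut}, it suffices to prove $|w_\pm(t_0)|\prec\eps^{1.05}$.

For real $t$, \eqref{eq:stone} bounds $|w_+-w_-|$ by $C\sup_\theta|\hat f_0(\mu\theta-t\mathbf e)|$. Since $\mu^2+\kappa^2+t^2=2\lambda_j^2\leq2$, Lemma \ref{l:low} and \eqref{eq:cut} give
\begin{equation}\label{eq:jump}
|w_+(t)-w_-(t)|\prec\eps^{1.05},\qquad t_0-\delta\leq t\leq t_0+\delta .
\end{equation}

On the disc, $\mu'=-t/\mu=-1+O(\delta)$, because $\kappa^2=O(\delta)$. As $\mu$ is real for real $t$, it follows that $\im\mu=-(1+O(\delta))\im t$. On the support of $f_0$ we have $|x_\perp-y_\perp|\geq R/2$ and $|x-y|\leq2BR$. Therefore
\[
|x-y|-|x_n-y_n|\geq\frac R{16B},\qquad\delta|x-y|\leq\frac{2R}{B^2}.
\]
With $\Gamma=R/(20B)$, we deduce from \eqref{eq:green} that
\[
|w_+(t)|\leq Ce^{-\Gamma|\im t|}\ \text{ for }\im t\leq0,\qquad
|w_-(t)|\leq Ce^{-\Gamma|\im t|}\ \text{ for }\im t\geq0 .
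\]

Let $\chi(t)=\exp(-\Gamma(t-t_0)^2/2\delta)$. Then $|\chi|\leq1$ on the real axis, and $|\chi|\leq e^{-\Gamma\delta/2+\Gamma|\im t|}$ on $|t-t_0|=\delta$. Since $\Gamma\delta=R/(20B^4)$, the function $\chi w_+$ is negligible on the lower semicircle, and $\chi w_-$ is negligible on the upper one.

Put $t_*=t_0-i\eps^2$. We integrate $\chi w_+/(t-t_*)$ around the lower half-disc and $\chi w_-/(t-t_*)$ around the upper half-disc, and add. The result is $2\pi i\chi(t_*)w_+(t_*)$. The semicircles contribute a negligible amount. By \eqref{eq:jump}, the diameter contributes $\prec\eps^{1.05}\log(1/\eps)$. As $|\chi(t_*)|\geq1$, we obtain $|w_+(t_*)|\prec\eps^{1.05}$.

By \eqref{eq:green}, $|w_+|\leq C$ for $|t-t_0|\leq1/(BR)$. Cauchy's estimate then gives $|w_+(t_*)-w_+(t_0)|\leq CBR\eps^2$. This proves the bound for $w_+(t_0)$, and \eqref{eq:jump} gives it for $w_-(t_0)$.
\end{proof}

We can now compare the two energies.

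\begin{lemma}\label{l:pos}
We have
\[
\int_{\Real^n}\frac{\eta_n^2}{(1+|\eta|)^6}\,|\hat f(\eta)|^2\,d\eta\prec\eps^{2.1}.
\]
\end{lemma}

\begin{proof}
Let $t=\pm t_j$. We apply \eqref{eq:born} at $\lambda=\lambda_j$ with $v=v_t$. By \eqref{eq:amp} and \eqref{eq:beam}, its left side is
\[
(Tv_t,v_t)=\frac1{4\pi^2}\iint A\Big(\frac{\xi(\phi,t)}{\lambda_j},\frac{\xi(\phi',t)}{\lambda_j}\Big)e^{im(\phi'-\phi)}\,d\phi\,d\phi' .
\]
We expand $A=\sum A_{ab}$; by \eqref{eq:Aab} and \eqref{eq:H2}, $\sum\|A_{ab}\|_\infty\leq C$. The circles have radius $\kappa/\lambda_j$, so by Lemma \ref{l:circle}(ii) the terms with $a\leq\lambda_1R$ have a negligible sum. The sum of the others is $\prec e^{-3\psi(\lambda_1R)/\lambda_1}\leq\eps^3$. Thus $|(Tv_t,v_t)|\prec\eps^3$.

For the last term of \eqref{eq:born}, we use Lemma \ref{l:core} in $|y|\leq R/2$, and \eqref{eq:supbound} and \eqref{eq:fsize} outside. This gives
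\[
\||V|^{1/2}\Res_0^\pm Vv_t\|_{L^2}^2\prec\eps^{2.1}+\eps^2\int_{|y|\geq R/2}|V|\,dy\prec\eps^{2.1}+\eps^{2.5}.
\]
By \eqref{eq:Tbound}, that term is $\prec\eps^{2.1}$. Now put
\[
h_t(\eta)=|\eta+t\mathbf e|^2-\lambda_j^2=q(\eta)+2t\eta_n,\qquad q(\eta)=|\eta|^2-\kappa^2 .
\]
Taking real parts in \eqref{eq:born}, we have shown that for each of the four values of $t$
\begin{equation}\label{eq:four}
\Big|\,\mathrm{p.v.}\!\int\frac{|\hat f(\eta)|^2}{h_t(\eta)}\,d\eta-(2\pi)^n\int V|F|^2\,dx\Big|\prec\eps^{2.1}.
\end{equation}

Let $\Omega=\{q>2t_2|\eta_n|+\eps^3\}$. On $\Omega$ all four functions $h_t$ exceed $\eps^3$. The complement of $\Omega$ is the union of the two balls $|\eta\pm t_2\mathbf e|^2\leq1+\eps^3$. On it $|\hat f|\prec\eps^{1.1}$, by Lemma \ref{l:low} with $t=\pm t_2$ and the $C^1$ bound in \eqref{eq:fsize}. The same $C^1$ bound shows that the principal value over the shell $|h_t|\leq\eps^3$ is $O(\eps^3)$. The rest of the complement contributes $\prec\eps^{2.2}\log(1/\eps)$. Hence \eqref{eq:four} holds with the first integral taken over $\Omega$.

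We add the expressions for $t=\pm t_2$ and subtract those for $t=\pm t_1$. The terms $\int V|F|^2$ cancel, and we are left with
\begin{equation}\label{eq:diff}
\int_\Omega\Big(\frac{2q}{q^2-4t_2^2\eta_n^2}-\frac{2q}{q^2-4t_1^2\eta_n^2}\Big)|\hat f|^2\,d\eta\prec\eps^{2.1}.
\end{equation}
On $\Omega$, both denominators lie in $(0,q^2]$. So the bracket is at least
\[
\frac{8(t_2^2-t_1^2)\eta_n^2}{q^3}\geq\frac{8(1-\lambda_1^2)\eta_n^2}{(1+|\eta|)^6}.
\]
Together with the bound for $\hat f$ off $\Omega$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
Let $\Lambda=\eps^{-1/(200(n+3))}$. In the ball $|\eta|\leq\Lambda$ we use \eqref{eq:fsize} where $|\eta_n|\leq\eps^{1/40}$, and Lemma \ref{l:pos} with the Cauchy--Schwarz inequality elsewhere. We find
\[
\int_{|\eta|\leq\Lambda}|\hat f|\,d\eta\prec\Lambda^{n-1}\eps^{1+1/40}+\Lambda^{n/2+3}\eps^{1.05-1/40}\prec\eps^{1.02}.
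\]
Fix a Schwartz function $\varphi$ whose Fourier transform is supported in the unit ball and equals one near zero, and put $\varphi_\Lambda=\Lambda^n\varphi(\Lambda\,\cdot)$. Then $|\varphi_\Lambda*f(x^0)|\prec\eps^{1.02}$.

Write $V=V'+V''$ as in \eqref{eq:class}. The moments of $\varphi$ of positive order vanish, so Taylor's formula gives $\varphi_\Lambda*(V'F)=V'F+O(\Lambda^{-N})$. The function $V''$ is negligible on $|x-x^0|\leq1$, and $\int_{|x|\geq1}|\varphi_\Lambda|=O(\Lambda^{-N})$. If $N\geq400(n+3)$, then $\Lambda^{-N}\leq\eps^2$, and we conclude that $|f(x^0)|\prec\eps^{1.02}$. By \eqref{eq:lower},
\[
|V(x^0)|\leq CR^{C_n}\eps^{1.02}\leq CR^{C_n-N/100}e^{-1.01\psi(R)} .
\]
Lemma \ref{l:psi}(i) gives $1.01\psi(R)\geq\psi(|x^0|)$. Since $C_n$ does not depend on $N$, we may require $N\geq100(C_n+2)$. The proposition follows on taking $R$ large.
\end{proof}

\section{The inverse problem}\label{s:ip}

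In this section we deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:pw}]
The decay of $V$ implies that of $\alpha_\lambda(l)$, by \eqref{eq:beta} and \eqref{eq:Qab}. For the converse, replacing $V$ by $\lambda_2^{-2}V(\cdot/\lambda_2)$, we may assume that $\lambda_2=1$.

Let $K\geq1+2\sup\jx^N|V|$, and take $R_0$ and $L_0$ from Proposition \ref{p:main}. Put $L_1=\max(1,L_0,R_0/\log2)$. We claim that, if $L\geq L_1$, $M$ is a positive integer, and \eqref{eq:H2} holds for $\psi_{M,L}$, then so does \eqref{eq:H1}.

To see this, note that $k\mapsto k\log(1+r/(Lk))$ is increasing and concave, and vanishes at $k=0$. Hence \eqref{eq:H2} holds for $\psi_{k,L}$ whenever $k\leq M$, and
\[
\psi_{k+1,L}(r)\leq\psi_{k,L}(r)+\log(1+r).
\]
The bound \eqref{eq:H1} holds for $k=0$. Suppose that it holds for some $k<M$. Proposition \ref{p:main} then gives it for $k+1$ in $|x|\geq R_0$. In $|x|\leq R_0$ it holds by the choice of $K$, because the second term of \eqref{eq:psi} is at most $R_0/L\leq\log2$ there. The claim follows by induction.

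Suppose now that $\alpha_{\lambda_j}(l)=O(e^{-c'l^\sigma})$ for $j=1,2$. We take $L=\ell M^{1/\sigma-1}$, with $\ell$ a large constant. Since $\log(1+t)\leq t^\sigma/\sigma$,
\[
\psi_{M,L}(r)\leq N\log(1+r)+\sigma^{-1}(r/\ell)^\sigma .
\]
So there is one $K$ for which \eqref{eq:H2} holds for all $M\geq1$ and all sufficiently large $\ell$. We fix this $K$, enlarged as above if necessary, and then fix such an $\ell\geq L_1$. The claim gives
\[
|V(x)|\leq K\Big(1+\frac{|x|}{\ell M^{1/\sigma}}\Big)^{-M}\qquad\text{for all integers }M\geq1 .
\]
For $|x|\geq\ell$ we choose $M=\lfloor(|x|/\ell)^\sigma\rfloor$. Then $|V(x)|\leq K2^{-M}$, which is the required bound.

If instead $\alpha_{\lambda_j}(l)=O(l^{-\infty})$, we fix $M$ and choose $K$ so that \eqref{eq:H2} holds for $L=1$, and hence for all $L\geq1$. The claim gives $V=O(|x|^{-M})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
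Theorem \ref{thm:pw}, applied first to $V$ and then to $W$, shows that $W$ is exponentially decaying. We now use Novikov's theorem \cite{No}, in the form given in \cite[Theorem 1.1]{UV}: for $n\geq3$, two real potentials in $e^{-c|x|}L^\infty(\Real^n)$, $c>0$, with the same scattering matrix at one positive energy are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
This is a category argument, which is possible because $N$ is finite. For a positive integer $k$, let $\mathcal K_k$ be the set of $W=W'+W''$ such that $W'$ satisfies \eqref{eq:class} with $C=k$ and $|W''|\leq ke^{-|x|/k}$. These sets increase to $\cV_N$, and each is weak-$*$ sequentially compact in $L^\infty$.

Let $E_k$ be the set of real Schwartz functions $V$ for which there exist $W\in\mathcal K_k$ and $\lambda_1,\lambda_2\in[1/k,k]$ with
\[
\lambda_2-\lambda_1\geq\frac1k,\qquad\sup_{|p|\leq k}|\hat V-\hat W|\geq\frac1k,\qquad
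S_V(\lambda_j)=S_W(\lambda_j),\ \ j=1,2 .
\]
We show that $E_k$ is closed. Let $V_i\in E_k$ converge to $V$ in the Schwartz space. After passing to a subsequence, the corresponding energies converge, and the corresponding $W_i$ converge weak-$*$ to some $W\in\mathcal K_k$. By the uniform decay, $\hat W_i\to\hat W$ locally uniformly. So the first two conditions pass to the limit, and the third does by Lemma \ref{l:cont}.

By Theorem \ref{thm:exp}, no $E_k$ meets $C_c^\infty(\Real^n)$. The complement $\mathcal G$ of $\bigcup E_k$ is therefore a $G_\delta$ set containing all real test functions, and so it is dense. If $V$ is Schwartz, $W\in\cV_N$, $V\neq W$, and the scattering matrices agree at two energies, then $V\in E_k$ for large $k$. Thus $\mathcal G$ has the stated property.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:symbol}]
If $V$ is Schwartz or exponentially decaying, then $S_V(\lambda)-\Id$ is smoothing, by \eqref{eq:Qab} and \eqref{eq:Aab}. Hence $S_W(\lambda)-S_0(\lambda)$ is smoothing. For $n\geq3$, two real classical symbols of order $-2$ whose scattering matrices at one energy differ by a smoothing operator agree modulo Schwartz functions; see \cite{JS}, or \cite[Theorem 1.3]{CJ} with $k=1$ and $l=0$. So $W$ is Schwartz, and the theorems apply. The last statement is the case $V=0$.
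\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:acoustic}]
After a dilation, $\lambda_2=1$, and the potential at the lower energy is $\lambda_1^2V$. Lemmas \ref{l:low} and \ref{l:core} use only the data at the higher energy and the free resolvent, so they are unchanged. In the proof of Lemma \ref{l:pos}, we apply \eqref{eq:born} at $\lambda_1$ to the potential $\lambda_1^2V$ and divide by $\lambda_1^2$. The first Born terms still cancel, and the second fraction in \eqref{eq:diff} is multiplied by $\lambda_1^2<1$. That fraction is positive on $\Omega$, so the lower bound for the bracket persists. Proposition \ref{p:main} therefore holds for this problem too, and the three proofs above apply as they stand.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{2} (1975), 151--218.

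\bibitem{CJ} T. J. Christiansen and M. S. Joshi, \emph{Higher order scattering on asymptotically Euclidean manifolds}, Canad. J. Math. \textbf{52} (2000), 897--919.

\bibitem{ER} G. Eskin and J. Ralston, \emph{Inverse scattering problem for the Schr\"odinger equation with magnetic potential at a fixed energy}, Comm. Math. Phys. \textbf{173} (1995), 199--224.

\bibitem{Fa} L. D. Faddeev, \emph{Inverse problem of quantum scattering theory II}, J. Soviet Math. \textbf{5} (1976), 334--396.

\bibitem{FSU} J. Feldman, M. Salo and G. Uhlmann, \emph{The Calder\'on Problem: An Introduction}, Amer. Math. Soc., 2025.

\bibitem{GN} P. G. Grinevich and R. G. Novikov, \emph{Transparent potentials at fixed energy in dimension two. Fixed-energy dispersion relations for the fast decaying potentials}, Comm. Math. Phys. \textbf{174} (1995), 409--446.

\bibitem{JS} M. S. Joshi and A. S\'a Barreto, \emph{Recovering asymptotics of short range potentials}, Comm. Math. Phys. \textbf{193} (1998), 197--208.

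\bibitem{Kh} N. N. Khuri, \emph{Analyticity of the Schr\"odinger scattering amplitude and nonrelativistic dispersion relations}, Phys. Rev. \textbf{107} (1957), 1148--1156.

\bibitem{LM} F. Loran and A. Mostafazadeh, \emph{Potentials with identical scattering properties below a critical energy}, arXiv:1902.04297.

\bibitem{Ma} A. Martin, \emph{Extension of the axiomatic analyticity domain of scattering amplitudes by unitarity I}, Nuovo Cimento A \textbf{42} (1966), 930--953.

\bibitem{Ne} R. G. Newton, \emph{Construction of potentials from the phase shifts at fixed energy}, J. Math. Phys. \textbf{3} (1962), 75--82.

\bibitem{No} R. G. Novikov, \emph{The inverse scattering problem at fixed energy for the three-dimensional Schr\"odinger equation with an exponentially decreasing potential}, Comm. Math. Phys. \textbf{161} (1994), 569--595.

\bibitem{NH} R. G. Novikov and G. M. Henkin, \emph{The $\bar\partial$-equation in the multidimensional inverse scattering problem}, Uspekhi Mat. Nauk \textbf{42} (1987), no. 3, 93--152.

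\bibitem{QXZ} D. Qiu, X. Xu and Y. Zhao, \emph{Uniqueness and stability for inverse potential scattering with multiple wavenumbers}, arXiv:2610.14978.

\bibitem{Sa} P. C. Sabatier, \emph{Asymptotic properties of the potentials in the inverse-scattering problem at fixed energy}, J. Math. Phys. \textbf{7} (1966), 1515--1531.

\bibitem{UV} G. Uhlmann and A. Vasy, \emph{Fixed energy inverse problem for exponentially decreasing potentials}, Methods Appl. Anal. \textbf{9} (2002); arXiv:math/0307253.

\bibitem{Wa} G. N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge University Press, 1944.

\bibitem{WY} R. Weder and D. Yafaev, \emph{On inverse scattering at a fixed energy for potentials with a regular behaviour at infinity}, Inverse Problems \textbf{21} (2005), 1937--1952.

\end{thebibliography}

\end{document}
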